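# Yamabe constants of products with Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akutagawa, Florit and Petean asked whether the Yamabe constant of $M\times\mathbb R^k$ is attained by a function of the Euclidean variable whenever $M$ carries a positive Yamabe metric. We show that the answer is yes for Einstein metrics, in all dimensions, and no for general Yamabe metrics. This determines the Yamabe constant of $S^m\times\mathbb R^k$. It also shows that the Yamabe invariant of $S^2\times S^2$ exceeds that of $\mathbb{CP}^2$.

## 1. Introduction

Let $(M^m,g)$ be closed and connected, with constant positive scalar curvature. Put
$$N=m+k,\qquad p=\frac{2N}{N-2},\qquad a_N=\frac{4(N-1)}{N-2},\qquad \Lambda=\frac{\mathrm{Scal}_g}{a_N}.$$
The Yamabe constant of the Riemannian product is
$$Y(M\times\mathbb R^k)=a_N\inf_{u\in H^1\setminus\{0\}}\frac{\int(|\nabla u|^2+\Lambda u^2)}{\|u\|_p^2}.$$
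Let $Y_{\mathbb R^k}(M\times\mathbb R^k)$ be the same infimum over functions of $y\in\mathbb R^k$ alone. It equals $a_N(\mathrm{Vol}(M)\int Q^p\,dy)^{2/N}$, where $Q$ is the positive radial ground state of $-\Delta Q+\Lambda Q=Q^{p-1}$ on $\mathbb R^k$ (see [K]).

Akutagawa, Florit and Petean [AFP, Theorem 1.1] proved that the Yamabe invariant $\sigma$ satisfies
$$\sigma(M\times M')\ge Y(M\times\mathbb R^k)\quad\text{for every closed $k$-manifold }M'.\tag{1.1}$$
They asked: *is $Y=Y_{\mathbb R^k}$ whenever $g$ is a Yamabe metric?*

**Previous results.** For $k=1$ and Einstein metrics the answer is yes [P]. For $m,k\ge2$ the following was known.

- $Y(M\times\mathbb R^k)<\sigma(S^N)$ [AFP], and a smooth positive minimizer exists [R].
- Petean and Ruiz [PR3] checked numerically, in low dimensions, that $Q$ is stable.
- There are non-sharp lower bounds in [ADH1, PR1, PR2]. For $N=4,5$ the best ones I know are those of Ruiz and Vázquez Juárez [RV], tabulated below.

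To my knowledge, $Y(S^m\times\mathbb R^k)$ was not known for any $m,k\ge2$.

**Theorem 1.** *Let $m,k\ge2$, and let $(M^m,g)$ be a closed connected Einstein manifold of positive scalar curvature. Every smooth positive solution of*
$$-\Delta u+\Lambda u=u^{p-1}\quad\text{on }M\times\mathbb R^k\tag{1.2}$$
*that tends to $0$ at infinity has the form $Q(|y-y_0|)$. Consequently $Y(M\times\mathbb R^k)=Y_{\mathbb R^k}(M\times\mathbb R^k)$.*

For $m=2$ this covers all metrics of constant positive scalar curvature. For $m\ge3$, "Einstein" cannot be replaced by "Yamabe".

**Theorem 2.** *Let $m\ge3$ and $k\ge1$. Every positive Yamabe metric on $M^m$ satisfies $Y/Y_{\mathbb R^k}\ge(a_N/a_m)^{m/N}$. This constant is less than $1$, and it is the infimum of $Y/Y_{\mathbb R^k}$ over the positive Yamabe metrics on $S^m$.*

**Corollary 3.** *For every closed surface $M'$,*
$$\sigma(S^2\times M')\ \ge\ Y(S^2\times\mathbb R^2)\ \ge\ 18\pi\ >\ 12\sqrt2\,\pi=\sigma(\mathbb{CP}^2).$$

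The last equality is LeBrun's theorem [L]. The values of $Y_{\mathbb R^k}$ computed numerically in [AFP] give the following table. No proof below uses numerics.

| Manifold | Previous lower bound for $Y/\sigma(S^N)$ | $Y/\sigma(S^N)$ | $Y$ |
|---|---|---|---|
| $S^2\times\mathbb R^2$ | 0.785 | 0.9649… | 59.40… |
| $S^2\times\mathbb R^3$ | 0.75 | 0.9544… | 75.39… |
| $S^3\times\mathbb R^2$ | 0.83 | 0.9897… | 78.18… |

The Ammann–Dahl–Humbert surgery constant satisfies $\Lambda_{4,1}\ge(\gamma-4\gamma^3/27)\,\sigma(S^4)$, where $\gamma=Y(S^2\times\mathbb R^2)/\sigma(S^4)$ [ADH2, §4]. Its lower bound therefore improves from $43.9$ [RV] to $51.2$.

**Method.** Dolbeault and Zhang [DZ] carry out the nonlinear carré du champ computation for a weight that is not the model one. They keep the resulting defect terms and absorb them into the first-order term, using bounds from a maximum principle. The argument below is similar, in elliptic form, with a weight given by the non-explicit function $Q$. The starting identity is Obata's [O]. Integrating by parts separately on each fibre follows Dolbeault, Esteban and Loss [DEL]. The new ingredients are the bounds on $Q$ in §3 and the vector field in §5, which treats the two factors differently.

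**Notation for §§2–7.** Normalize $\mathrm{Ric}_g=(m-1)g$ and set
$$n=k-1,\quad d=N-2,\quad\theta=\frac m{N-1},\quad\nu=1-\theta,\quad b=\frac{m-1}d,\quad\lambda=\frac1{1+2b},\quad\tau=\frac n{n+3}.$$
Then
$$m\nu=n\theta,\qquad k-\theta=\nu N,\qquad d/\lambda=n+3m-3,\qquad b\le\theta,\qquad \tfrac14\le\tau\le1-\tfrac3N.$$
Write $r=|y|$. A dot denotes $r\,\partial_r$.

## 2. Preliminaries

**Lemma 4.** *Let $u$ be as in Theorem 1. Then $|\nabla u|+|\nabla^2u|\le Cu$. After a translation, $u$ is radial in $y$ and $|\nabla\log(u/Q)|\le C\exp(-\delta r)$ for some $\delta>0$.*

*Proof.* The first assertion follows from the Harnack inequality and Schauder estimates. Since $u\to0$, comparison with exponentials gives, for each small $\epsilon>0$,
$$C_\epsilon^{-1}\exp(-(\sqrt\Lambda+\epsilon)r)\le u\le C_\epsilon\exp(-(\sqrt\Lambda-\epsilon)r).\tag{2.1}$$
The same bounds hold for $Q$.

Apply moving planes [GNN] in any direction of $\mathbb R^k$. On a half-space, the reflected solution minus $u$ can have a negative minimum only in the fixed compact set $\{(p-1)u^{p-2}\ge\Lambda\}$. So the procedure starts. By the strong maximum principle and Hopf's lemma, it continues up to a hyperplane of symmetry. All these hyperplanes contain the barycentre of $u$, so $u$ is radial about that point.

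By (2.1), $u^{p-1}+Q^{p-1}=O(\exp(-(\sqrt\Lambda+2\delta_1)r))$ for small $\delta_1>0$. Let $\bar u$ be the mean of $u$ over $M$. The function $f=\|u-\bar u\|_{L^2(M)}$ satisfies, weakly,
$$-\Delta f+(\Lambda+\lambda_1(M))f\le C\exp(-(\sqrt\Lambda+2\delta_1)r).$$
For small $\delta_1$, comparison and local estimates show that $u-\bar u$ and its gradient are $O(\exp(-(\sqrt\Lambda+\delta_1)r))$. Now integrate
$$\big(r^n(Q\bar u'-Q'\bar u)\big)'=r^n\big(Q^{p-1}\bar u-Q\,\overline{u^{p-1}}\big)$$
from infinity. Together, these estimates give $Q\nabla u-u\nabla Q=O(\exp(-(2\sqrt\Lambda+\delta_1/2)r))$. Divide by $Qu$ and use (2.1). ∎

Put $v=u^{-2/d}$ and $V=Q^{-2/d}$. Equation (1.2) becomes
$$2v\Delta v-N|\nabla v|^2+\frac{m(m-1)}{N-1}v^2=\frac4d.$$
Let $^\circ$ denote the trace-free part on $M\times\mathbb R^k$, and set $T[v]=(\nabla^2v)^\circ+v\,\mathrm{Ric}^\circ/d$. Differentiating the equation gives
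$$\nabla\Delta v=\frac Nv(\nabla^2v)^\circ\nabla v-\frac{m(m-1)}{N-1}\nabla v.$$
The Ricci tensor is parallel, and $\operatorname{div}(\nabla^2v)^\circ=\frac{N-1}N\nabla\Delta v+\mathrm{Ric}\,\nabla v$. This yields Obata's identity
$$\operatorname{div}\big(v^{1-N}T[v]\big)=0.\tag{2.2}$$

## 3. Two bounds for the ground state

The tensor $S=(d/V)\,T[V]$ is bounded and trace-free, and $\operatorname{div}(V^{-d}S)=0$. Let $S_r,S_a,S_M$ be its eigenvalues on $\partial_r$, on the $n$ angular directions of $\mathbb R^k$, and on $TM$. Define
$$w=\dot V/V,\qquad x=\frac{r^2S_r}{m\nu},\qquad\xi=2x-\dot x,\qquad h=w-\theta x.$$
Both $w/r^2$ and $x/r^2$ are smooth even functions of $r$. It is classical that $Q'<0$ for $r>0$ and that $-Q'/Q\to\sqrt\Lambda$. Hence $w>0$, and $w/r$ has a positive limit at infinity.

The divergence condition reads $\dot S_r+(k-dw)S_r+mS_M=0$. With the trace condition it gives
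$$r^2S_M=\nu[\xi+(dw-k)x],\qquad r^2S_a=-\theta[\xi+(dw-n)x].\tag{3.1}$$
By the definition of $S$, we have $r^2(S_M-S_a)=(m-1)r^2-dw$ and $r^2(S_r-S_a)=d(\dot w-2w+w^2)$. Therefore
$$dw(1+x)=(m-1)r^2+(k-\theta)x-\xi,\tag{3.2}$$
$$\dot w=(2-h)w+\frac{\theta\xi}d,\qquad\dot h=(2-w)h+\frac{m\xi}d.\tag{3.3}$$

**Lemma 5.** *For $r>0$ we have $0<x\le b\lambda r^2$, and $e:=\xi/x$ satisfies $0<e\le1$.*

*Proof.* **Step 1: behaviour at infinity.** By (3.2),
$$(x/r)'=\frac{dw-n+\theta}{r}\cdot\frac xr+\frac{dw}{r^2}-(m-1).$$
The coefficient of $x/r$ has a positive limit, and $x/r=O(r)$. Variation of constants from infinity shows that $x/r$ has a finite positive limit. Hence $x>0$ for large $r$. Also $\xi=-r^3(x/r^2)'$ is positive at arbitrarily large $r$.

**Step 2: $x>0$ and $\xi>0$.** Put $\Psi=dw-(m-1)r^2$ and $\Phi=h(1+x)-2x$. Equations (3.2) and (3.3) give two systems:
$$\dot x=(dw+2-k+\theta)x+\Psi,\qquad\dot\Psi=(2-\theta)\Psi+\theta(k-\theta)x-dw^2,$$
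and
$$\begin{aligned}\dot\xi&=(dw+2-k-\theta x)\xi+dw\,\Phi,\\ \dot\Phi&=\Big(2-w-\frac\xi{1+x}\Big)\Phi+\Big(\frac2{1+x}+\frac{m(1+x)}d\Big)\xi-2\theta x^2.\end{aligned}\tag{3.4}$$
Regard each as a linear system for a pair $(f_1,f_2)$. The off-diagonal coefficients are positive and the source is nonpositive. So the quadrant $\{f_1\le0,\ f_2\le0\}$ is forward invariant.

Let $\mu>0$ be the integrating factor of the first equation, so that $(\mu f_1)'$ has the sign of $f_2$. Near $0$, $\mu$ is comparable to $r^{k-2-\theta}$ or to $r^{k-2}$. Hence $\mu f_1\to0$ as $r\to0$.

Suppose $f_1(r_1)\le0$ for some $r_1>0$. Then $\mu f_1$ attains its minimum over $(0,r_1]$, and at that point $f_1\le0$ and $f_2\le0$. So $f_1\le0$ from there on, which contradicts Step 1.

**Step 3: the upper bound for $x$.** Let $x_0,w_0,\Phi_0$ be the limits of $x/r^2,\ w/r^2,\ \Phi/r^2$ at $0$. Since $\xi>0$, we have $0<x\le x_0r^2$. Since $\mu\xi$ is positive and vanishes at $0$, we have $\Phi_0\ge0$. This means $w_0\ge(2+\theta)x_0$.

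By (3.2), $dw_0=m-1+(k-\theta)x_0$. Therefore $x_0\le(m-1)/(n+3m-3)=b\lambda$. Moreover $h>0$ near $0$, and hence everywhere by (3.3).

**Step 4: $e\le1$.** Put $\Pi=h(1+x)/x-1$ and $\Theta=dw\Pi-n-\theta x$. By (3.4),
$$\dot e=(e-1)(e-n-\theta x+dw)+\Theta.\tag{3.5}$$

I claim that $\dot\Theta>0$ wherever $\Theta=0$ and $e\ge1$. At such a point $\Pi>0$. Also $h<2$, since otherwise $dw\Pi>d(2+\theta x)>n+\theta x$. So $\dot w>0$ by (3.3). Using $e\ge1$ and $w\Pi=(n+\theta x)/d$, we find
$$\dot\Pi=2h+\frac{he}x-w(\Pi+1)+\frac{m(1+x)e}d\ \ge\ \Pi+\frac{2m-1}d.$$
Hence $\dot\Theta>dw\Pi-\theta x(2-e)\ge n$, which proves the claim.

We have $e(0)=0$. Suppose $(r_0,r_1)$ is a component of $\{e>1\}$. Then (3.5) gives $\Theta(r_0)\ge0$. By the claim, $\Theta>0$ on $(r_0,r_1)$, and also at $r_1$ if $r_1$ is finite. A finite $r_1$ is impossible, because (3.5) would give $\dot e(r_1)>0$.

If $r_1=\infty$, then $dw-\theta x\ge w\to\infty$, and (3.5) forces $e\to\infty$. So $\dot x=(2-e)x$ is eventually negative, which contradicts Step 1. ∎

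## 4. The carré du champ inequality on a fibre

Define
$$F=\nabla_Mv,\quad G=\partial_rF,\quad A=\frac{\Delta_Mv}m,\quad W=\nabla_M^2v-Ag,\quad B=\frac{\dot v-wv}{r^2}.$$
Then
$$v\,\nabla\log(v/V)=rB\,\partial_r+F,\qquad\nabla_MB=\frac Gr-\frac{wF}{r^2}.\tag{4.1}$$
For fixed $r>0$, let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(M,v^{1-N}\mathrm{vol}_g)$.

**Lemma 6.** *Let $c\in\mathbb R$ and $X=A-cB$. Then*
$$\begin{aligned}\Big(1-\frac{cw}{r^2}\Big)\|F\|^2+\frac cr\langle G,F\rangle\le{}&\|X\|\Big[(m-2)\|F\|^2+m\big(\sqrt2\|A\|+\|W\|\big)^2\Big]^{1/2}\\&+\frac{\sqrt2\,m}{m-1}\|A\|\|W\|+\frac16\|W\|^2.\end{aligned}$$

*Proof.* Put $j=(N-1)|F|^2/v$, $K=mA-j$ and $\mathcal S=(N-1)\int_Mv^{-N}W(F,F)$. For every function $f$ we have $\langle f,K\rangle=-\langle\nabla_Mf,F\rangle$.

Pair the identity $\operatorname{div}_MW=(m-1)(\nabla_MA+F)$ with $F$. Separately, take $f=j$. This gives the analogues of the two identities in [DZ, Lemma 2]:
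$$\|F\|^2-\langle A,K\rangle=\frac{\mathcal S-\|W\|^2}{m-1},\qquad\langle j,K\rangle=\frac{\|j\|^2}{N-1}-2\langle A,j\rangle-2\mathcal S.\tag{4.2}$$

The second identity implies $\|j\|^2\le(m+2)\langle A,j\rangle+2\mathcal S$. Since $W$ is trace-free, $|\mathcal S|\le\sqrt{1-1/m}\,\|W\|\|j\|$. Hence $\|j\|\le(m+2)\|A\|+2\sqrt{1-1/m}\,\|W\|$, and
$$\frac{\mathcal S}{m-1}\le\frac{\sqrt2\,m}{m-1}\|A\|\|W\|+\frac2m\|W\|^2.\tag{4.3}$$
Here we used $2m^3-(m+2)^2(m-1)=(m-2)^2(m+1)\ge0$.

Next, $\|K\|^2=m\langle A,K\rangle-\langle j,K\rangle$. So (4.2) and (4.3) give
$$\begin{aligned}\|K\|^2&\le(m-2)\langle A,K\rangle+2m\|A\|^2+2\mathcal S\\&=(m-2)\|F\|^2+2m\|A\|^2+\frac{(m-2)\|W\|^2+m\mathcal S}{m-1}\\&\le(m-2)\|F\|^2+m\big(\sqrt2\|A\|+\|W\|\big)^2.\end{aligned}$$

By (4.1), the left side of the lemma equals $\|F\|^2-\langle A,K\rangle+\langle X,K\rangle$. Now apply (4.2), (4.3), the bound for $\|K\|$, and $\frac2m-\frac1{m-1}\le\frac16$. ∎

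## 5. The main identity

Define the following functions of $r$:
$$\rho=\frac{br^2}{n+3},\qquad t=\frac1{1+\rho},\qquad s=tx,\qquad\alpha=1+\tau s,\qquad c=1+\frac{1+\tau}2s,$$
$$z=\frac{\theta c+2t-e}\alpha,\qquad L=-\nu\tau sz,\qquad D=(N-2)\rho-x.$$
Then $\dot s=(2t-e)s$. Lemma 5 says that $x\le(n+3)\lambda\rho$. It follows that
$$\alpha-1\le n\lambda\rho t=n\lambda(1-t),\qquad D\ge\frac{3(m-2)x}{n+3}\ge\frac{3(m-2)(\alpha-1)}n\ge0.\tag{5.1}$$
We also have
$$\tau c\le\alpha\le c\le1+x,\qquad t^3c^2\le\alpha^2,\qquad|z|\le2+\theta.\tag{5.2}$$
The second bound holds because $c/\alpha\le1+(1-\tau)s/2\le1+3\rho/2\le t^{-3/2}$. The third follows from $0<e\le1$ and $\theta(1-\tau)/2\le2\tau$.

Finally, (3.2) and Lemma 5 give
$$br^2\le w(1+x)\le br^2+\frac{\nu Nx}d\le(2+\theta)b\lambda r^2,\tag{5.3}$$
and hence
$$1-\frac{cw}{r^2}\ge\lambda(1-\theta b)\ge\lambda\nu(1+\theta).\tag{5.4}$$

Let $\varphi$ solve $\dot\varphi=(w+L)\varphi$ with $\varphi(0)=1$. Put
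$$H=T[v]-\frac vdS,\qquad\mathcal Y=\varphi\,(\alpha rB\,\partial_r+F),$$
$$J=v^{1-N}\Big[H\mathcal Y+\frac{\nu s\varphi}r\big(|F|^2\partial_r-rBF\big)\Big].$$

**Lemma 7.** *Let $P=\partial_r(rB)+(w-1)B$, $Z=P-\theta(A-B)$ and $X=A-cB$. Then $\operatorname{div}J=\varphi v^{1-N}(I_1+I_2)$, where*
$$I_1=\frac{N-1}NZ\big[\alpha Z+\theta(\alpha-1)(X+\alpha zB)\big]+m\nu\Big[X^2+\Big(\alpha s\rho-\frac{(1-\tau)^2s^2}4\Big)B^2\Big]+|W|^2,$$
$$I_2=(\alpha+1)|G|^2-\frac sr\big[\nu(\tau z-1)+\tau w\big]G\cdot F+\frac{\nu s}{r^2}\big[w(1+x+D)-(k+2t-e)\rho+L\big]|F|^2.$$

*Proof.* We divide all terms by $\varphi v^{1-N}$. There are three contributions.

**(i) The divergence of $H$.** Identity (2.2) for $v$ and for $V$ gives $\operatorname{div}(v^{1-N}H)=v^{1-N}S(rB\,\partial_r+F)$. By (3.1), pairing with $\mathcal Y$ contributes
$$m\nu\alpha xB^2+\frac{\nu x}{r^2}(e+dw-k)|F|^2.$$

**(ii) The term $H\cdot\nabla\mathcal Y$.** The tensor $H$ is the trace-free part of $\nabla^2v-(v/V)\nabla^2V$. The relevant blocks are as follows.

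| Block | $\nabla^2v-(v/V)\nabla^2V-B\,\mathrm{Id}$ | $\varphi^{-1}\nabla\mathcal Y-\alpha B\,\mathrm{Id}$ |
|---|---|---|
| radial | $P$ | $\alpha P+(\dot\alpha+\alpha L)B$ |
| angular | $0$ | $0$ |
| $TM$ | $(A-B)g+W$ | $(A-\alpha B)g+W$ |
| the two mixed blocks | $G$ and $G$ | $G+(w+L)F/r$ and $\alpha(G-wF/r)$ |

Use the algebraic identity
$$P_1P_2+mX_1X_2-\frac{(P_1+mX_1)(P_2+mX_2)}N=\frac{N-1}N(P_1-\theta X_1)(P_2-\theta X_2)+m\nu X_1X_2.$$
The contribution is
$$\begin{aligned}&\frac{N-1}NZ\big[\alpha Z+\theta(\alpha-1)A+(\dot\alpha+\alpha L)B\big]+m\nu(A-B)(A-\alpha B)+|W|^2\\&\qquad+(\alpha+1)|G|^2+\frac{L-(\alpha-1)w}r\,G\cdot F.\end{aligned}$$

**(iii) The second part of $J$.** The field $|F|^2\partial_r-rBF$ is orthogonal to $\nabla(v/V)$, so no cubic terms appear. By (4.1), it contributes
$$\frac{\nu s}{r^2}\big[2t-e+n-1+L-(d-1)w\big]|F|^2+\frac{\nu s}rG\cdot F-m\nu sAB.$$

Add the three contributions. The terms containing $F$ or $G$ give $I_2$, because $x=(1+\rho)s$ and $1-t=t\rho$. The others give $I_1$, because
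$$\theta(\alpha-1)c+\dot\alpha+\alpha L=\theta(\alpha-1)\alpha z,$$
$$(A-B)(A-\alpha B)-sAB+\alpha xB^2=X^2+\Big(\alpha s\rho-\frac{(1-\tau)^2s^2}4\Big)B^2.\qquad∎$$

## 6. Positivity on each fibre

**Proposition 8.** *For each $r>0$ we have $\int_Mv^{1-N}(I_1+I_2)\ge0$. Equality implies that $F=0$ and $B=0$ on that fibre.*

*Proof.* Set
$$\Gamma=\frac32\,\nu bt\,\frac{\alpha-1}\alpha,$$
$$\mathcal X^2=m\nu\|X\|^2,\quad\mathcal B^2=m\nu\,\alpha(\alpha-1)\rho\|B\|^2,\quad\mathcal W=\|W\|,\quad\mathcal A=\Gamma\sqrt{2/\nu}\,\|A\|.$$
Multiply Lemma 6 by $\Gamma$. Estimate the first term on its right side by $\Gamma\|X\|\sqrt E\le\frac34\mathcal X^2+\Gamma^2E/(3m\nu)$. We obtain $\int_Mv^{1-N}(I_1+I_2)\ge\mathcal J_1+\mathcal J_2$, where
$$\mathcal J_1=\int_Mv^{1-N}I_1-\frac34\mathcal X^2-\frac13\Big(\mathcal A+\frac{\Gamma\mathcal W}{\sqrt\nu}\Big)^2-\frac{m\sqrt\nu}{m-1}\mathcal A\mathcal W-\frac\Gamma6\mathcal W^2,$$
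$$\mathcal J_2=\int_Mv^{1-N}I_2+\frac{\Gamma c}r\langle G,F\rangle+\Big[\Gamma\Big(1-\frac{cw}{r^2}\Big)-\frac{(m-2)\Gamma^2}{3m\nu}\Big]\|F\|^2.$$
We show that $\mathcal J_1$ controls $B$ and that $\mathcal J_2$ controls $F$.

### The term $\mathcal J_1$

Since $(1-\tau)s\le3\rho$, we have $\alpha s\rho-(1-\tau)^2s^2/4\ge\tau\alpha s\rho=\alpha(\alpha-1)\rho$. Completing the square in $Z$ gives
$$\int_Mv^{1-N}I_1\ge\mathcal X^2+\mathcal B^2+\mathcal W^2-\frac{(N-1)\theta^2(\alpha-1)^2}{4N\alpha}\big(\|X\|+\alpha|z|\|B\|\big)^2.$$
Note that $N/\lambda\ge N+2(m-1)\ge3m$. By (5.1) and (5.2), the subtracted term is at most
$$\frac{m\lambda}{4N}\big(\sqrt{1-t}\,\mathcal X+\sqrt t\,|z|\,\mathcal B\big)^2\le\frac{\mathcal X^2+(2+\theta)^2\mathcal B^2}{12}.$$

Put $\omega=9\nu b^2\lambda/(2\theta)$. Use $\|A\|\le\|X\|+c\|B\|$, the bounds (5.1) and (5.2), $t^2(1-t)\le\frac14$, and $\nu b^2\le\nu\theta^2\le\frac4{27}$. They give
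$$\mathcal A\le\sqrt\omega\Big(\frac{\sqrt{\alpha-1}}{2\alpha}\mathcal X+\frac{\mathcal B}{\sqrt\alpha}\Big),\qquad\frac\Gamma{\sqrt\nu}\le\frac{\alpha-1}{\sqrt3\,\alpha}.$$
Since $\frac{\alpha-1}{\alpha^2}+\frac1\alpha+\frac{(\alpha-1)^2}{\alpha^2}=1$, the Cauchy–Schwarz inequality yields
$$\mathcal A^2\le\omega\Big(\frac{\mathcal X^2}4+\mathcal B^2\Big),\qquad\Big(\mathcal A+\frac{\Gamma\mathcal W}{\sqrt\nu}\Big)^2\le\omega\Big(\frac{\mathcal X^2}4+\mathcal B^2\Big)+\frac{\mathcal W^2}3.$$
Also $\Gamma\le\frac32\nu\theta\le\frac38$, and
$$\frac{m\sqrt\nu}{m-1}\mathcal A\mathcal W\le\frac34\mathcal W^2+\frac{\nu m^2}{3(m-1)^2}\mathcal A^2.$$
With $\Omega=\frac\omega3\big(1+\frac{\nu m^2}{(m-1)^2}\big)$, we conclude that
$$\mathcal J_1\ge\Big(\frac16-\frac\Omega4\Big)\mathcal X^2+\Big(1-\frac{(2+\theta)^2}{12}-\Omega\Big)\mathcal B^2+\Big(\frac14-\frac19-\frac1{16}\Big)\mathcal W^2.\tag{6.1}$$

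Let $\zeta=n/m$, so that $\nu=\zeta/(1+\zeta)$. Using $b^2\lambda\le\theta^2/(1+2\theta)$ and $m-1\ge m/2$, we get
$$\frac23\Omega=\frac{\nu b^2\lambda}\theta+\frac{\nu\,nm}{(n+m-1)(n+3m-3)}\le\frac\nu{\zeta+3}+\frac{\nu\zeta}{(\zeta+\frac12)(\zeta+\frac32)}.$$
The first term on the right is at most $\min(\nu/3,\,1/7)$, because $\zeta+4+3/\zeta>7$. The second is at most $\min(2\nu/7,\,1/6)$, because $\zeta+2+\frac3{4\zeta}>\frac72$ and $\zeta+3+\frac{11}{4\zeta}>6$. Thus
$$\Omega\le\tfrac{13}{14}\min\big(\nu,\tfrac12\big).$$

The function $(2+\theta)^2/12+\frac{13}{14}\min(1-\theta,\frac12)$ is increasing on $[0,\frac12]$ and decreasing on $[\frac12,1]$. Its maximum is $\frac{25}{48}+\frac{13}{28}=\frac{331}{336}$. So all three coefficients in (6.1) are positive, and
$$\mathcal J_1\ge\tfrac5{336}\,\mathcal B^2.\tag{6.2}$$

### The term $\mathcal J_2$

By (3.2) and $(k+2)\rho=br^2$, the last bracket in $I_2$ equals
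$$\frac{\nu Nx}d+wD+\frac{eD}d+2(1-t)\rho+L\ \ge\ wD-\nu s(\tau z-1).$$
By (5.4) and $b\lambda\ge x/r^2$,
$$\Gamma\Big(1-\frac{cw}{r^2}\Big)\ge\Big(\frac{\nu s}r\Big)^2\,\frac{3(1+\theta)\tau}{2\alpha}.$$
By (5.3), (5.1), $x/(1+x)\ge(\alpha-1)/\alpha$ and $bn\le m$,
$$\frac{\nu swD}{r^2}\ge\frac{3\nu bt(m-2)}n\Big(\frac{\alpha-1}\alpha\Big)^2\ge4\cdot\frac{(m-2)\Gamma^2}{3m\nu}.$$

The total coefficient of $\langle G,F\rangle$ in $\mathcal J_2$ is $-\nu s\,\Sigma(z)/r$, where
$$\Sigma(z)=\tau z-1+U-\frac{3bt\tau c}{2\alpha},\qquad U=\frac{\tau w}\nu.$$
Completing the square in $G$ gives
$$\mathcal J_2\ge\Big(\frac{\nu s}r\Big)^2\Big[\frac{3(1+\theta)\tau}{2\alpha}+\frac{3wD}{4\nu s}-R(z)\Big]\|F\|^2,\qquad R(z)=\tau z-1+\frac{\Sigma(z)^2}{4(\alpha+1)}.\tag{6.3}$$

It remains to bound $R(z)$. Let $z_0=(\theta c+2t)/\alpha$, so that $z_0-1\le z\le z_0$, and write $\Sigma_0=\Sigma(z_0)$. Since $b\le\theta$ and $\tau c\le\alpha$, we have $\Sigma_0\ge-1-\theta/2$. Hence $\Sigma\ge-5/2$ on $[z,z_0]$. So $R$ is increasing on this interval, and $R(z)\le R(z_0)$.

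We need three upper bounds:
$$\tau z_0-1\le\frac{\tau(2+\theta)-1}\alpha,\qquad\tau z_0\le\theta+\frac2{1+x},\qquad U\le\frac{2x+\frac32D}{1+x}.\tag{6.4}$$
The first follows from $\theta\tau(c-1)\le\alpha-1$. The second follows from $\tau c\le\alpha$ and $\alpha=1+\tau tx$. For the third, (5.3) gives $(1+x)U\le[(N-1)(x+D)+\tau Nx]/d$; now use $\tau N\le N-3$ and $N\ge4$.

From (6.4),
$$\Sigma_0\le\theta-1+\frac2{1+x}+U\le1+\theta+\frac{3D}{2(1+x)}.$$
If $\Sigma_0\le1+\theta$, then $\Sigma_0^2\le(1+\theta)^2$. Otherwise $U>2x/(1+x)$, so $\Sigma_0\le U(1+x)/x$ and
$$\Sigma_0^2-(1+\theta)^2\le2\Sigma_0(\Sigma_0-1-\theta)\le\frac{3UD}x\le\frac{3wD}{\nu s}.$$
In both cases, since $\tau\le1$ and $(1+\theta)^2\le4$,
$$R(z_0)\le\frac{\tau(2+\theta)-1+\frac14(1+\theta)^2}\alpha+\frac{3wD}{8\nu s}\le\frac\tau\alpha\Big[1+\theta+\frac{(1+\theta)^2}4\Big]+\frac{3wD}{8\nu s}.$$
Substituting into (6.3) gives
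$$\mathcal J_2\ge\Big(\frac{\nu s}r\Big)^2\,\frac{\tau(1-\theta^2)}{4\alpha}\,\|F\|^2.$$
Together with (6.2), this proves the proposition. ∎

## 7. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* By Lemma 7 and Proposition 8, the flux
$$\mathcal F(r)=r^n\int_MJ\cdot\partial_r$$
is nondecreasing. It tends to $0$ as $r\to0$, because $J$ is bounded there and $n\ge1$.

The functions $s,\alpha,L$ are bounded by (5.1) and (5.2). So $\varphi\le Cr^CV$ for $r\ge1$. By Lemma 4 and (4.1), $V/v$ is bounded, $|H|\le Cv$, and $|rB|+|F|\le Cv\exp(-\delta r)$. Therefore
$$|\mathcal F(r)|\le Cr^C\exp(-\delta r)\sup v^{4-N}.$$
This tends to $0$ as $r\to\infty$, since $N\ge4$ and $\inf v>0$.

Hence $\mathcal F\equiv0$, and Proposition 8 gives $F=0$ and $B=0$. By (4.1), $u/Q$ is constant. Equation (1.2) forces the constant to be $1$.

By [R], the infimum $Y(M\times\mathbb R^k)$ is attained by a smooth positive $H^1$ function whenever $m,k\ge2$ and $\mathrm{Scal}_g>0$. A multiple $u$ of this function solves (1.2). Its $L^p$ norms on unit balls tend to $0$ at infinity. The standard small-energy $L^\infty$ estimate then shows that $u\to0$ at infinity. So $u$ is a translate of $Q$, and $Y=Y_{\mathbb R^k}$. ∎

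*Proof of Corollary 3.* For $m=k=2$ we have $a_4=6$ and $\Lambda=1/3$. Let $E=\int_{\mathbb R^2}(|\nabla f|^2+f^2/3)$. The sharp Hausdorff–Young inequality [B] and Hölder's inequality give the classical bound
$$\|f\|_4^4\le\frac{16}{27}\|\hat f\|_{4/3}^4\le\frac{16}{27}E^2\int_{\mathbb R^2}\frac{\mathrm d\zeta}{(\frac13+4\pi^2|\zeta|^2)^2}=\frac{4E^2}{9\pi}.$$
Hence $Y_{\mathbb R^2}(S^2\times\mathbb R^2)\ge6\sqrt{4\pi}\sqrt{9\pi/4}=18\pi$. Now apply Theorem 1 and (1.1). ∎

## 8. Proof of Theorem 2

In this section $m\ge3$, $k\ge1$ and $q=2m/(m-2)$. All norms use the volume measure of $M$ normalized to mass one. This does not affect the ratio $Y/Y_{\mathbb R^k}$. By scaling, there is a constant $K_1$ such that
$$\inf_f\frac{\int_{\mathbb R^k}(|\nabla f|^2+\kappa f^2)}{\|f\|_p^2}=K_1\kappa^{m/N},\qquad K_1\|f\|_p^2\le N\Big(\frac{\|\nabla f\|_2^2}k\Big)^{k/N}\Big(\frac{\|f\|_2^2}m\Big)^{m/N}.\tag{8.1}$$

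**The lower bound.** This is the iterated Hölder argument of [ADH1]. Put $\ell=\mathrm{Scal}_g/a_m<\Lambda$ and $U=\|u\|_{L^2(\mathbb R^k)}$, a function on $M$. Apply (8.1) on each copy of $\mathbb R^k$. Then apply Hölder's inequality on $M$ with exponents $\frac{N-2}k$ and $\frac{N-2}{m-2}$, and the arithmetic–geometric mean inequality. This gives
$$K_1\ell^{m/N}\|u\|_p^2\le\|\nabla_yu\|_2^2+\ell\|U\|_q^2.$$
Since $g$ is a Yamabe metric,
$$\ell\|U\|_q^2\le\|\nabla U\|_2^2+\ell\|U\|_2^2\le\|\nabla_Mu\|_2^2+\Lambda\|u\|_2^2.$$
Hence $Y/Y_{\mathbb R^k}\ge(\ell/\Lambda)^{m/N}=(a_N/a_m)^{m/N}$.

**Sharpness.** Test with the product of a function $f$ on $M$ and a function of $y$. By (8.1),
$$\frac Y{Y_{\mathbb R^k}}\le\Big(1+\frac{\|\nabla f\|_2^2}{\Lambda\|f\|_2^2}\Big)^{m/N}\frac{\|f\|_2^2}{\|f\|_p^2}.\tag{8.2}$$

*Step 1: a dumbbell.* On $S^m=\mathbb R^m\cup\{\infty\}$ let
$$g_\epsilon=\big(U_1+\delta^{(m-2)/2}U_\epsilon\big)^{4/(m-2)}g_{\mathbb R^m},\qquad U_\epsilon(\zeta)=\Big(\frac{2\epsilon}{\epsilon^2+|\zeta|^2}\Big)^{(m-2)/2}.$$
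Fix $\delta>0$. Since $-\Delta U_\epsilon=\frac{m(m-2)}4U_\epsilon^{q-1}$, the scalar curvature of $g_\epsilon$ lies between two positive constants independent of $\epsilon$. By conformal invariance, the embedding $H^1\subset L^q$ is then uniform in $\epsilon$.

As $\epsilon\to0$, the metric converges, outside a neck of vanishing volume, to two round spheres of radii $1$ and $\delta$. The smaller sphere has volume fraction $\beta=\delta^m/(1+\delta^m)$. Points have zero capacity, so there are cutoffs $0\le\chi_\epsilon\le1$ that approximate its indicator function and satisfy $\|\nabla\chi_\epsilon\|_2\to0$.

Suppose $f_\epsilon$ is bounded in $L^2$ and $\|\nabla f_\epsilon\|_2\to0$. By Rellich's theorem and the uniform embedding, there are constants $c_1,c_2$ such that $\|f_\epsilon-c_1-c_2\chi_\epsilon\|_q\to0$ along a subsequence. It follows that the first positive Laplace eigenvalue $\mu$ tends to $0$, and that the next one stays bounded away from $0$. It also follows that a suitable first eigenfunction $\phi$ satisfies
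$$\|\phi-(\chi_\epsilon-\beta)\|_q\to0.$$
Split a function $\psi$ of mean zero into a multiple of $\phi$ and an orthogonal part. This gives
$$\|\psi\|_2^2\le\frac{\|\nabla\psi\|_2^2}\mu,\qquad\|\psi\|_q^2\le\Big(\frac{\|\phi\|_q^2}{\mu\|\phi\|_2^2}+C_\delta\Big)\|\nabla\psi\|_2^2.\tag{8.3}$$
The limit of $\|\phi\|_q^2/\|\phi\|_2^2$ as $\epsilon\to0$ is asymptotic to $\beta^{-2/m}$ as $\beta\to0$.

*Step 2: a Sobolev inequality with constants as extremals.* Fix $\eta>0$. For all real $t$,
$$|1+t|^q\le1+qt+C_\eta t^2+(1+\eta)|t|^q.$$
Write $f=\bar f+\psi$, where $\bar f$ is the mean of $f$. Integrating and raising to the power $2/q$ gives
$$\|f\|_q^2\le\bar f^{\,2}+C_\eta\|\psi\|_2^2+(1+\eta)\|\psi\|_q^2.$$
Choose $\delta$ small and then $\epsilon$ small. By (8.3),
$$\|f\|_q^2-\|f\|_2^2\le\frac{1+2\eta}{\mu\beta^{2/m}}\|\nabla f\|_2^2\quad\text{on }(S^m,g_\epsilon).\tag{8.4}$$
Set $\ell=\mu\beta^{2/m}/(1+3\eta)$. Since $\mu\to0$, we may also assume that $a_m\ell<\min\mathrm{Scal}_{g_\epsilon}$.

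*Step 3: Yamabe metrics.* Lohkamp [Lo] proved the following. If $(M,g)$ is closed of dimension at least $3$ and $f<\mathrm{Scal}_g$ is smooth, then there are smooth metrics converging to $g$ in $C^0$ whose scalar curvatures converge uniformly to $f$.

Take such metrics $\tilde g_j\to g_\epsilon$ with $\mathrm{Scal}_{\tilde g_j}\to a_m\ell$. Let $f_j>0$ be Yamabe minimizers for $\tilde g_j$ with $\|f_j\|_q=1$. Comparison with the constant function gives
$$\|\nabla f_j\|_2^2+\ell\|f_j\|_2^2\le\ell+o(1).$$
By (8.4) and the choice of $\ell$, this forces $\|\nabla f_j\|_2\to0$. So $f_j\to1$ in $H^1$ and in $L^q$.

In particular, the functions $f_j^q$ are uniformly integrable. Moser iteration and the De Giorgi estimate, applied to the Yamabe equation, therefore give a uniform Hölder bound. These estimates use no derivatives of the metrics. Thus $f_j\to1$ uniformly.

The metrics $f_j^{4/(m-2)}\tilde g_j$ are therefore positive Yamabe metrics. They converge to $g_\epsilon$ in $C^0$, and their scalar curvatures tend to $a_m\ell$.

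Apply (8.2) to these metrics with $f=\beta+\phi$, which satisfies $\|\nabla f\|_2^2\le\mu\|f\|_2^2$ for $g_\epsilon$. Let $j\to\infty$ and then $\epsilon\to0$, so that $\|f\|_2^2/\|f\|_p^2\to\beta^{2/N}$. We obtain
$$\inf\frac Y{Y_{\mathbb R^k}}\le\Big(\beta^{2/m}+(1+3\eta)\frac{a_N}{a_m}\Big)^{m/N}.$$
Finally let $\delta\to0$ and $\eta\to0$. ∎
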